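# Poisson boundaries of finitely generated linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which non-degenerate random walks of finite second moment on finitely generated linear groups have trivial Poisson boundary. This proves the characterisation conjectured by Erschler and Frisch, and solves the Stability Problem for the Liouville property for all linear groups and all metabelian groups. When the Zariski closure is reductive, we also identify the boundary with a finite product of flag varieties. The identification holds over every field and for every measure of finite entropy, with no discreteness or moment assumption.

## 1. Introduction

Let $\mu$ be a probability measure on a countable group $\Gamma$, and let $x_n=g_1\cdots g_n$ be the random walk with independent increments of law $\mu$. The measure is *non-degenerate* if its support generates $\Gamma$ as a semigroup. It is *Liouville* if all bounded $\mu$-harmonic functions are constant, that is, if the Poisson boundary is trivial.

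Brofferio and Schapira [BS] showed that, under a first moment condition, the Poisson boundary of a walk on $GL_d(\mathbb Q)$ is a product of real and $p$-adic flag varieties. For a general linear group, one wants to know when the boundary is trivial, and what it is when it is not.

### 1.1. When is the boundary trivial?

The Stability Problem asks whether the Liouville property of simple random walk on a finitely generated group is independent of the generating set.

Erschler and Frisch [EF] solved it for linear groups in positive characteristic. In characteristic zero they found a sufficient condition for the Liouville property and conjectured that it is necessary. Erschler, Frisch and Rychnovsky [EFR] treated further examples, including the torsion-free Baumslag group. They also obtained a characterisation conditional on a conjecture about Laurent polynomials.

Let $\Gamma$ be a finitely generated linear group over an algebraically closed field $K$. If $\Gamma$ is not virtually solvable, it is non-amenable by the Tits alternative, so no non-degenerate measure is Liouville. Otherwise, after conjugation, it has an upper triangular subgroup $\Gamma_0$ of finite index.

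Following [EF], call a pair $i<j$ *valid* if some unipotent $u\in\Gamma_0$ has principal submatrix $I+cE_{ij}$, with $c\ne0$, on the indices $i,\dots,j$. We call $u$ a *witness*. Put
$$\chi_{ij}(g)=g_{ii}/g_{jj},\qquad A_{ij}=\chi_{ij}(\Gamma_0)\subset K^*.$$

For a finitely generated group $A\subset K^*$, let $\dim A$ be the Krull dimension of the ring it generates. This is the transcendence degree of that ring over the prime field in positive characteristic, and the transcendence degree plus one in characteristic zero. Call $A$ **small** if $\operatorname{rank}A\le2$ or $\dim A\le2$. A measure on $A$ is *centred* if its mean in $A\otimes\mathbb R$ is zero.

**Theorem A.** *Let $\mu$ be a non-degenerate measure of finite second moment on a finitely generated, virtually solvable linear group $\Gamma$. Let $\mu_0$ be the law of the first return to $\Gamma_0$. Then $\mu$ is Liouville if and only if, for every valid pair, $A_{ij}$ is small and $(\chi_{ij})_*\mu_0$ is centred.*

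**Corollary.** *Let $\Gamma$ be a finitely generated group that is linear over a field, or metabelian. Either all symmetric non-degenerate measures of finite second moment on $\Gamma$ are Liouville, or none is. The first alternative passes to finitely generated subgroups.*

For symmetric measures, Theorem A is the characterisation conjectured in [EF], with their blocks taken modulo scalars. The case left open there is characteristic zero with $\dim A=3$ and $\operatorname{rank}A\ge3$. We settle it in §3. We do not answer their further question whether such groups are non-Liouville for every non-degenerate measure of finite entropy.

### 1.2. What is the boundary?

For discrete subgroups of real semisimple groups, the boundary was identified under moment conditions by Ledrappier [L] and Kaimanovich [K]. For Zariski dense discrete subgroups, Chawla, Forghani, Frisch and Tiozzo [CFFT] need only finite entropy. We remove discreteness and allow any field.

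A *place* $v$ of a field $K$ will mean either an embedding into $K_v=\mathbb C$, or a discrete non-archimedean absolute value with completion $K_v$. The field $K_v$ need not be locally compact.

**Theorem B.** *Let $\mathcal R$ be a finitely generated integral domain with fraction field $K$, and let $G\subset GL_d$ be a split connected semisimple $K$-group. Let $\mu$ be a measure of finite entropy on $G(K)\cap GL_d(\mathcal R)$ whose support generates a Zariski dense subgroup of $G$.*

1. *For each place $v$ there is a parabolic subgroup $P_v$, described in §5.2, such that $x_nP_v$ converges in probability to a point $\xi_v\in(G/P_v)(K_v)$.*
2. *For some finite set $S$ of places, $\prod_{v\in S}(G/P_v)(K_v)$ with the law of $(\xi_v)_{v\in S}$ is the Poisson boundary.*

*If $K$ is a number field or has positive characteristic, $S$ can be chosen to depend only on $\mathcal R$.*

This covers every finitely generated linear group whose Zariski closure has reductive identity component $H$. First pass to the intersection with $H$, and enlarge the field so that $H$ splits. The map $H\to H^{\rm ad}\times H/[H,H]$ has finite kernel and abelian second factor. So the walk has the same asymptotic entropy, and hence the same boundary, as its projection to $H^{\rm ad}$.

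Finite entropy cannot be dropped [CF]. Nor can finite generation of $\mathcal R$: the group $PSL_2(\overline{\mathbb F}_p)$ carries a non-Liouville measure of finite entropy [FHTV], while $\overline{\mathbb F}_p$ has no places. Theorem B does not contain [BS], which allows all subgroups of $GL_d(\mathbb Q)$ under a moment condition.

### 1.3. Standard facts

Replacing $\mu$ by a convolution power of $(\delta_1+\mu)/2$ does not change the bounded harmonic functions. Passing to the first return law on a finite index subgroup does not change the Poisson boundary. It also preserves non-degeneracy, symmetry, finite entropy and finite second moment.

We use two entropy criteria, both for $H(\mu)<\infty$.

* (Derriennic; Kaimanovich–Vershik [KV].) The measure is Liouville if and only if $H(x_n)=o(n)$.
* (Kaimanovich [K, §4].) If $\xi$ is the limit point in a $\mu$-boundary, then $-\frac1n\log\mathbb P(x_n\mid\xi)$ converges almost surely to a constant. The constant is zero exactly when this boundary is the Poisson boundary.

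## 2. Reduction to signed sums

We may assume $\Gamma=\Gamma_0$. Fix a valid pair $(i,j)$ with witness $u$, and write $\chi=\chi_{ij}$ and $A=A_{ij}$. By §1.3 we may assume $\mu(1),\mu(u)>0$. This does not affect whether $\chi_*\mu$ is centred. Write
$$\mu=\eta\,\frac{\delta_1+\delta_u}{2}+(1-\eta)\mu',\qquad 0<\eta<1.$$

Realise the increments, for $t\in\mathbb Z$, as $g_t=u^{b_t\epsilon_t}h_t$. With probability $\eta$ we have $b_t=1$ and $h_t=1$. Otherwise $b_t=0$ and $h_t$ has law $\mu'$. The $\epsilon_t\in\{0,1\}$ are fair bits, independent of the environment $\mathcal E=(b_t,h_t)_{t\in\mathbb Z}$.

Define a two-sided walk on $A$ by $a_0=1$ and $a_t=a_{t-1}\chi(h_t)$. Its step law is $\chi_*\mu$. Put
$$\Sigma_n=\sum_{t=1}^n b_t\epsilon_ta_t\in K,\qquad H_n=H(\Sigma_n\mid\mathcal E).$$
Moving the copies of $u$ to the left gives
$$x_n=u_n\,h_1\cdots h_n,\qquad (u_n)_{ij}=c\,\Sigma_n, \tag{1}$$
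where $u_n$ is a product of conjugates of $u$. In particular $H(x_n)\ge H_n$.

The main step is the following statement.

**Proposition 1.** *Let $A\subset K^*$ be finitely generated, and let $(a_t)_{t\in\mathbb Z}$ be a random walk on $A$ with $a_0=1$. Assume its step law has finite second moment, charges $1$, and has support generating $A$. Suppose that the walk is not centred or that $A$ is not small.*

*Then there is a homomorphism $\nu$ from $A$ to a totally ordered abelian group such that, almost surely, for some $m\ge1$,*
$$1\ne\sum_{t\in J}\pm a_t \tag{2}$$
*for all signs and all finite sets $J\subset\{t:|t|\ge m,\ \nu(a_t)\ge0\}$.*

**Proof of the "only if" part of Theorem A.** Suppose the condition fails for $(i,j)$, so that Proposition 1 applies. Call a time $s$ *good* if $b_s=1$ and (2) holds for the walk $(a_{s+t}/a_s)_t$. For a large fixed $m$, each time is good with probability at least $\eta/2$. Goodness depends only on $\mathcal E$.

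The elements $a_s$, for good $s\in m\mathbb Z$, satisfy no non-trivial relation with coefficients $0,\pm1$. Indeed, dividing such a relation by a term with least $\nu$ would contradict (2). Thus, given $\mathcal E$ and all the other bits, $\Sigma_n$ determines the bits at the good times in $m\mathbb Z\cap[1,n]$. Hence
$$H(x_n)\ge H_n\ge\lfloor n/m\rfloor\,\frac\eta2\log2,$$
and $\mu$ is not Liouville. ∎

## 3. Proof of Proposition 1

Let $F$ be the field generated by $A$.

### 3.1. Two easy cases

*The walk is not centred.* We use the following fact:

$(*)$ The logarithms of the absolute values of $F$ separate the points of $A\otimes\mathbb R$.

To see this, take the orders of vanishing along the prime divisors of a normal projective model of $F$. They are integer valued, so their common kernel in $A\otimes\mathbb R$ is $A_1\otimes\mathbb R$, where $A_1$ consists of the elements of $A$ algebraic over the prime field. In positive characteristic $A_1$ is finite. In characteristic zero it lies in a number field. The absolute values of that field extend to $F$, and they separate $A_1\otimes\mathbb R$ by Dirichlet's $S$-unit theorem.

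Now choose an absolute value with $\mathbb E\log|a_1|\ne0$, and put $\nu=-\log|\cdot|$. By the law of large numbers, $\sum_{t:\nu(a_t)\ge0}|a_t|<\infty$ almost surely. This gives (2).

*The transcendence degree of $F$ is at least three.* Choose a valuation $\nu$ of $F$ taking $\mathbb Z$-independent values on three algebraically independent elements of $A$. The walk $\nu(a_t)$ is transient, so $\nu(a_t)\ne0$ for large $|t|$. A sum of elements of positive valuation cannot equal $1$.

From now on **the walk is centred, $F$ has characteristic zero and transcendence degree two, and $\operatorname{rank}A\ge3$.**

### 3.2. Local expansions

Let $\mathcal O=\mathbb C\{z_1,z_2\}$ be the ring of convergent power series. Fix algebraically independent $x,y\in A$, and put $A'=\langle x,y\rangle$.

**Lemma 2.** *The field $F$ embeds in $\operatorname{Frac}\mathcal O$ so that every $a\in A$ has the form*
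$$a=c(a)\,z^{k(a)}e^{L(a)},\qquad c(a)\in\mathbb C^*,\quad k(a)\in\mathbb Z^2,\quad L(a)\in\mathcal O,\quad L(a)(0)=0 .$$
*The maps $c,k,L$ are homomorphisms. The maps $c$ and $L$ are trivial on $A'$, and $k(A')$ has rank two.*

*Proof.* Write $F=\mathbb Q(x,y,w)$ with $w$ integral over $\mathbb Q[x,y]$. Choose a non-zero $D\in\mathbb Q[x,y]$ divisible by the discriminant of the minimal polynomial of $w$. Choose it so that $Da$ and $Da^{-1}$ are integral over $\mathbb Q[x,y]$ for all $a$ in a finite generating set of $A$.

Substitute $x=X$ and $y=X^MY$, with $M>\deg D$. Then $D$ becomes a monomial times a unit of $\mathbb C\{X,Y\}$, and therefore so does the discriminant. The Abhyankar–Jung theorem [PR] says that a monic polynomial over $\mathbb C\{X,Y\}$ with such a discriminant has its roots in $\mathbb C\{X^{1/N},Y^{1/N}\}$ for some $N$. Taking $z_1=X^{1/N}$ and $z_2=Y^{1/N}$ gives the embedding.

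The ring $\mathcal O$ is factorial, hence integrally closed. For each generator $a$, the elements $Da$ and $Da^{-1}$ therefore lie in $\mathcal O$. Their product is $D^2$, so each is a monomial times a unit. This gives the stated form. The remaining claims follow from its uniqueness. ∎

Let $\psi:A\to\mathbb R$ be a non-zero homomorphism vanishing on $A'$. The step law of $(k,\psi)(a_t)$ is then not supported on an affine plane of $\mathbb R^3$. By Esseen's concentration inequality [Es],
$$\mathbb P\big((k,\psi)(a_t)\in \mathcal C\big)\le C|t|^{-3/2}\quad\text{for every unit cube }\mathcal C\text{ and all }t\ne0. \tag{3}$$

Suppose first that $c(A)$ is infinite. By $(*)$ there is an absolute value $|\cdot|'$ on $\mathbb Q(c(A))$ for which $\psi=-\log|c|'$ is non-zero. Let $\nu=(k_1,k_2,\psi)$, ordered lexicographically. If $\nu(a)\ge0$, the constant term of $a$ is $c(a)$ when $k(a)=0$, and is zero otherwise. By (3),
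$$\mathbb E\sum_{t:\ k(a_t)=0,\ \psi(a_t)\ge0}|c(a_t)|'<\infty .$$
Taking constant terms proves (2).

**We may therefore assume that $c(A)$ is finite.** Then $|c|=1$, and $L\not\equiv0$ because $\operatorname{rank}A\ge3$.

Give $z_1,z_2$ positive, rationally independent weights $\omega_1,\omega_2$. Among the monomials occurring in the series $L(a)$, $a\in A$, let $s=z^p$ be the one of least weight. Normalise $\omega\cdot p=1$. All the other monomials that occur have weight at least $1/\theta$, for some $\theta<1$. Thus
$$a=c(a)\,e^{\lambda(a)s}\,z^{k(a)}e^{Q(a)}, \tag{4}$$
where $\lambda:A\to\mathbb C$ is a non-zero homomorphism vanishing on $A'$. Writing $|a|_A$ for word length, we have, for all small $\sigma>0$,
$$|Q(a)|\le C|a|_A\,\sigma^{1/\theta}\quad\text{on the torus } |z_1|=\sigma^{\omega_1},\ |z_2|=\sigma^{\omega_2}. \tag{5}$$

We take $\nu(a)=\omega\cdot k(a)$, and from now on write $k_t=k(a_t)$ and $\lambda_t=\lambda(a_t)$.

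The leading exponents $k_t$ form a recurrent planar walk, so leading terms alone cannot prove (2). The third dimension appears only in $\lambda_t$. We show that, at times when $k_t$ is small, the values $\lambda_t$ fall into very few clusters. An entire function vanishing to high order in each cluster then gives a linear functional separating $1$ from the signed sums in (2).

### 3.3. The clusters

Fix $0<\beta<1/100$ so small that
$$\beta+\theta(\tfrac12+\beta)<(1-\beta)(\tfrac12-3\beta). \tag{6}$$
Call a time $t$ *close* if $|k_t|\le|t|^\beta$.

**Lemma 3.** *Almost surely the following hold.*

(a) *$|a_t|_A\le|t|^{1/2+\beta}$ for all large $|t|$.*

(b) *$|\lambda_t|\ge|t|^{1/2-3\beta}$ for all close $t$ with $|t|$ large.*

(c) *For all large $j$, with $R=2^j$, the set $\Lambda_j=\{\lambda_t: t\text{ close},\ R\le|\lambda_t|<2R\}$ is covered by at most $3\sqrt j$ discs of radius $R^{1/2}$.*

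*Proof.* Part (a) follows from the law of the iterated logarithm.

For (b), apply (3) to the real or imaginary part of $\lambda$, whichever is non-zero. The probability of failure at time $t$ is $O(|t|^{2\beta+1/2-3\beta-3/2})=O(|t|^{-1-\beta})$, which is summable.

For (c), put $T=R^{1/2}$ and $D=T^{6\beta}$. By (b), for large $j$ the times contributing to $\Lambda_j$ satisfy $|t|\le T^6$ and $|k_t|\le D$. Consider positive times, and define stopping times
$$\tau_0=0,\qquad \tau_{i+1}=\min\{t>\tau_i:\ |k_t|\le D,\ |\lambda_t-\lambda_{\tau_i}|>T\}.$$
The discs of radius $T$ about the points $\lambda_{\tau_i}$ with $\tau_i\le T^6$ cover the relevant values. Given the past up to $\tau_i$, the probability that $\tau_{i+1}\le T^6$ is at most
$$\mathbb P\Big(\max_{0\le t\le T}|\lambda_t|>T\Big)+q,\qquad q=\mathbb P\big(|k_t|\le2D\text{ for some }t\in[T,T^6]\big).$$
The first term is $O(1/T)$ by Kolmogorov's inequality.

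The local limit theorem [Sp, §7] gives $\kappa>0$ such that $\mathbb P(k_t=y)=(\kappa+o(1))/t$ as $T\to\infty$, uniformly for $t\ge T^{1/2}$ and $y\in k(A)$ with $|y|\le2D$. So the expected number of visits to $0$ during $[T,2T^6]$ is $(5+o(1))\kappa\log T$. Started from any such $y$, the walk makes on average at least $(\frac{11}2-o(1))\kappa\log T$ visits to $0$ within time $T^6$. The strong Markov property gives $q\le\frac{10}{11}+o(1)$.

Hence $\mathbb P(\tau_{\lceil\sqrt j\rceil}\le T^6)\le(11/12)^{\sqrt j}$ for large $j$, which is summable. Negative times are treated in the same way. ∎

### 3.4. The separating functional

Fix a path satisfying Lemma 3. For each large $j$, say $j\ge j_0$, choose $Z_j\subset\Lambda_j$ with $|Z_j|\le3\sqrt j$ such that every point of $\Lambda_j$ is within $2\cdot2^{j/2}$ of $Z_j$. Put $\alpha=\beta/4$ and
$$\Phi(w)=\prod_{j\ge j_0}\ \prod_{\zeta\in Z_j}\Big(1-\frac w\zeta\Big)^{\lceil2^{\alpha j}\rceil}.$$
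This is an entire function with $\Phi(0)=1$. For $|w|\le r$ and $r\ge2$,
$$\log|\Phi(w)|\le\sum_j3\sqrt j\,\lceil2^{\alpha j}\rceil\log(1+r2^{-j})\le Cr^\alpha\sqrt{\log r}. \tag{7}$$
The same bound holds if any factors are omitted.

For $f\in\mathcal O[1/(z_1z_2)]$, let $[s^n]f$ be the coefficient of $z^{np}$ in $f$, and define
$$\varphi(f)=\sum_{n\ge0}\Phi^{(n)}(0)\,[s^n]f .$$
The coefficients $[s^n]f$ grow at most exponentially, while $|\Phi^{(n)}(0)|^{1/n}\to0$ by (7). So $\varphi$ is a well-defined linear functional, and $\varphi(1)=1$. To prove (2) it suffices to show that
$$\sum_{t:\ \nu(a_t)\ge0}|\varphi(a_t)|<\infty, \tag{8}$$
since the part of this sum with $|t|\ge m$ is then less than $1$ for large $m$.

Let $|t|$ be large with $\nu(a_t)\ge0$, and put $f_t=z^{k_t}e^{Q(a_t)}$. If $[s^n]f_t\ne0$, then $k_t\le np$ coordinatewise. Together with $\omega\cdot k_t\ge0$, this forces $n\ge0$ and $|k_t|\le C_0n$, for a constant $C_0\ge1$.

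Put $B_t=|t|^{\theta(1/2+\beta)}$. On the torus in (5) with $\sigma=1/B_t$, we have $|z^{k_t}|\le1$, and $Q(a_t)$ is uniformly bounded by Lemma 3(a). Cauchy's estimate gives $|[s^n]f_t|\le CB_t^n$.

Expanding $e^{\lambda_ts}$ and rearranging an absolutely convergent series, we obtain
$$\varphi(e^{\lambda_ts}f_t)=\sum_{n\ge0}\Phi^{(n)}(\lambda_t)\,[s^n]f_t .$$
By (4), therefore,
$$|\varphi(a_t)|\le C\sum_{n\ge|k_t|/C_0}|\Phi^{(n)}(\lambda_t)|\,B_t^n . \tag{9}$$
For any $r>0$, Cauchy's estimate also gives
$$|\Phi^{(n)}(\lambda_t)|\,B_t^n\le\Big(\frac{nB_t}{r}\Big)^n\max_{|w-\lambda_t|=r}|\Phi(w)|, \tag{10}$$
with the convention $0^0=1$. We split the sum in (9) into two ranges.

*Terms with $n\ge|t|^\beta/C_0$.* Take $r=n|t|$. Then $|\lambda_t|\le r\le Cn^{1+1/\beta}$. Since $\alpha(1+1/\beta)<1/2$, estimates (7) and (10) bound the term by
$$(B_t/|t|)^n\,e^{C\sqrt n}\le e^{-n}.$$
These terms contribute at most $2\exp(-|t|^\beta/C_0)$.

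*Terms with $n<|t|^\beta/C_0$.* These occur only if $t$ is close. Choose $R=2^j$ with $R\le|\lambda_t|<2R$, and take $r=R^{1-\beta}$. By Lemma 3(b), $R\ge\frac12|t|^{1/2-3\beta}$. So (6) gives $nB_t\le r$.

Some $\zeta\in Z_j$ is within $2R^{1/2}$ of $\lambda_t$. Hence $|1-w/\zeta|\le2R^{-\beta}$ on the circle $|w-\lambda_t|=r$. Applying (7) to the other factors, we find that on this circle
$$\log|\Phi(w)|\le CR^\alpha\sqrt{\log R}-R^\alpha(\beta\log R-\log2)\le-R^\alpha .$$
These terms contribute at most $(1+|t|^\beta)\exp(-|t|^{\alpha/3})$.

Both bounds are summable in $t$. This proves (8) and Proposition 1. ∎

## 4. End of the proof of Theorem A

The "if" part is essentially due to Erschler and Frisch. We include a short proof, based on their reduction to valid pairs and their cautiousness argument.

**Lemma 4.** *In the setting of §2, if $A$ is small and the walk is centred, then $H_n=o(n)$.*

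*Proof.* Suppose $\operatorname{rank}A\le2$. The walk is recurrent, so the number $R_n$ of distinct points among $a_1,\dots,a_n$ satisfies $\mathbb ER_n=o(n)$. Grouping equal terms shows that, given $\mathcal E$, the sum $\Sigma_n$ takes at most $(1+n/R_n)^{R_n}$ values. Hence $H_n=o(n)$.

Suppose $\dim A\le2$. The entropy of $\Sigma_n$ in a fixed environment is a subadditive process. By Kingman's theorem, after division by $n$ it converges almost surely to $h=\lim H_n/n$.

Represent $F$ by matrices over a purely transcendental subfield. The generators of $A$ and their inverses become matrices over $\mathbb F_p[X,Y]$ or $\mathbb Z[X]$, divided by a common polynomial $D$.

Fix $\varepsilon>0$ and put $r=\lceil\varepsilon\sqrt n\rceil$. By Donsker's theorem, the event $\max_{1\le t\le n}|a_t|_A\le r$ has probability bounded below as $n\to\infty$. On this event, the entries of $D^r\Sigma_n$ are polynomials of degree at most $Cr$. In characteristic zero their coefficients are at most $nC^r$ in absolute value. In both cases there are at most $\exp(Cr(r+\log n))$ possible values of $\Sigma_n$. So $h\le C\varepsilon^2$ for every $\varepsilon$, and $h=0$. ∎

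**Proof of the "if" part.** List the pairs $i<j$ in order of non-decreasing $j-i$. Let $N_r$ be the normal subgroup of unipotent elements of $\Gamma$ whose entries vanish at the first $r$ pairs. The last $N_r$ is trivial, and $\Gamma/N_0$ is abelian.

We show by descending induction that all bounded harmonic functions factor through $\Gamma/N_r$. Assume this for some $r\ge1$, and let $u\in N_{r-1}\setminus N_r$. Then $u$ is a witness for the $r$-th pair $(i,j)$, and we apply the construction of §2 to it.

The $(i,j)$ entry embeds $N_{r-1}/N_r$ in $(K,+)$. So by (1), for any bounded harmonic $f$, the value $f(x_n)$ is a function of $(\Sigma_n,\mathcal E)$. By stationarity, the mutual information between $\epsilon_1$ and $(\Sigma_n,\mathcal E)$ equals $H_n-H_{n-1}$. Lemma 4 shows that this tends to zero along a subsequence. By Pinsker's inequality, so does
$$\operatorname{Cov}\big(\epsilon_1,\ b_1f(x_n)\big)=\frac\eta4\big(f(u)-f(1)\big).$$
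Thus $f(u)=f(1)$. Applying this to the left translates of $f$ completes the induction. Finally, bounded harmonic functions on the abelian group $\Gamma/N_0$ are constant by the Choquet–Deny theorem. ∎

**Proof of the Corollary.** If $\mu$ is symmetric then so is $\mu_0$, and its images are centred. The remaining condition in Theorem A does not involve $\mu$. It passes to subgroups, because subgroups of small groups are small. This proves the linear case.

Let $\Gamma$ be finitely generated and metabelian. Take a primary decomposition of zero in the Noetherian $\mathbb Z[\Gamma/\Gamma']$-module $\Gamma'$. It embeds $\Gamma$ in a finite product of quotients, each of whose derived groups is torsion-free or a $p$-group. Such quotients are linear over fields, by Remeslennikov [R] and Wehrfritz [W] respectively. A walk on $\Gamma$ has zero asymptotic entropy exactly when all these projections do, so the linear case applies. ∎

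## 5. Proof of Theorem B

In §§5.1–5.2 we fix a place $v$. We use sup norms on vectors and operator norms on matrices. A subset of $G(K_v)$ is *bounded* if its elements and their inverses have bounded entries. No local compactness is used.

### 5.1. Norms of random products

Let $V$ be an absolutely irreducible representation of $G$ over $K$. We identify group elements with their matrices on $V\otimes K_v$.

**Lemma 5.** *For every $\varepsilon>0$ there are $m$ and $c>0$ such that, for every matrix $y$ and every matrix or vector $y'$:*

(i) $\mathbb P\big(\|yx_my'\|<c\|y\|\|y'\|\big)\le\varepsilon$;

(ii) $\mathbb P\big(\|g_n\cdots g_1y'\|<c\|g_n\cdots g_1\|\|y'\|\text{ for some }n\big)\le\varepsilon$.

*Proof.* Let $N=(\dim V)^2$. The support of $\mu^{\otimes N}$ generates a Zariski dense subgroup of $G^N$. Indeed, its closure contains the diagonal and the elements $(g^{-1}g',1,\dots,1)$ for $g,g'\in\operatorname{supp}\mu$. So it meets the first factor in a normal subgroup with abelian quotient. Since $G$ is perfect, it contains that factor, and likewise the others.

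By Burnside's theorem, the tuples that fail to span $\operatorname{End}V$ form a proper closed set $Z\subset G^N$. We claim that $\inf_m(\mu^{*m})^{\otimes N}(Z)=0$.

We use Furstenberg's argument. Let $\mathfrak m$ be an ultralimit of the Cesàro averages of these measures. It is a finitely additive stationary probability. Suppose $\mathfrak m(Z)>0$, and consider the irreducible closed sets of least dimension among those of positive mass. Distinct ones meet in null sets, so their maximal mass is attained, and only by finitely many of them. By stationarity, the support of $\mu^{\otimes N}$ permutes these finitely many sets. Their union is a non-empty proper closed invariant set, contradicting Zariski density.

We can therefore choose $m$ and $c$ so that, with probability at least $1-\varepsilon^N$, independent copies $h_1,\dots,h_N$ of $x_m$ satisfy $\max_i|\ell(h_i)|\ge c\|\ell\|$ for every linear form $\ell$ on matrices. By independence, $\mathbb P(|\ell(x_m)|<c\|\ell\|)\le\varepsilon$ for each $\ell$. Some entry of $yhy'$ is a linear form in $h$ of norm comparable to $\|y\|\|y'\|$. This proves (i).

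For (ii), put $z_n=g_n\cdots g_1$. There is $c_\varepsilon>0$ such that
$$\mathbb P\big(\|z_ny'\|<c_\varepsilon\|z_n\|\|y'\|\big)\le\varepsilon\qquad\text{for all } n,\ y'. \tag{11}$$
For $n\ge m$ this follows from (i), applied to $z_m$ with $y=g_n\cdots g_{m+1}$, and the tightness of $\|z_m\|$. For the finitely many $n<m$, use $\|z_ny'\|\ge\|y'\|/\|z_n^{-1}\|$.

Let $\tau$ be the first time at which $\|z_\tau y'\|<c_\varepsilon c_{1/2}\|z_\tau\|\|y'\|$. On $\{\tau\le M\}$ write $z_M=z'z_\tau$. With conditional probability at least $1/2$ we have $\|z_M\|\ge c_{1/2}\|z'\|\|z_\tau\|$, and then $\|z_My'\|<c_\varepsilon\|z_M\|\|y'\|$. By (11), $\mathbb P(\tau\le M)\le2\varepsilon$ for every $M$. This gives (ii). ∎

The next proof uses the idea of recording rare increments, from the pin-down method of [CFFT].

**Lemma 6.** $H(\lfloor\log\|x_n\|\rfloor)=o(n)$.

*Proof.* The norm $\|x_n\|$ is comparable to the maximum of $\|x_ne\|$ over basis vectors $e$. So it suffices to treat $\|x_ne\|$ for one such $e$.

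Fix a small $\varepsilon$, take $c$ from Lemma 5, and choose a finite set $E$ with $\mu(E)\ge1-\varepsilon$. Put $w_t=g_{t+1}\cdots g_ne$. Call $t$ *aligned* if
$$\|w_s\|\ge c\,\|g_{s+1}\cdots g_t\|\,\|w_t\|\qquad\text{for all }0\le s<t.$$
By Lemma 5(ii), conditionally on $w_t$, this has probability at least $1-\varepsilon$.

Mark step $i$ if $g_i\notin E$ or if $i-1$ is not aligned. Let $W_i=g_i$ for marked steps, and let $W_i$ be a blank symbol otherwise. Each step is marked with probability at most $2\varepsilon$. With $\mathsf h(x)=-x\log x$, we get
$$H(W_i)\le\delta(\varepsilon):=2\varepsilon+\sum_g\mathsf h\big(\min(\mu(g),2\varepsilon)\big).$$
Since $H(\mu)<\infty$, we have $\delta(\varepsilon)\to0$ as $\varepsilon\to0$.

Now consider the sum $\log\|x_ne\|=\sum_{i=1}^n\log(\|w_{i-1}\|/\|w_i\|)$. Each unmarked step contributes a bounded amount. Let $s+1,\dots,t$ be a maximal run of marked steps. If $t<n$, then $t$ is aligned, so the run contributes $\log\|g_{s+1}\cdots g_t\|$ up to an error $|\log c|$. If $t=n$, its increments determine its contribution exactly.

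So $(W_i)_{i\le n}$ determines $\log\|x_ne\|$ up to $O_\varepsilon(n)$. The entropy of the integer part is therefore at most $n\delta(\varepsilon)+O_\varepsilon(\log n)$. ∎

### 5.2. The limit flag

Fix a split maximal torus $T$ and a Borel subgroup $B\supset T$. Let $T^+$ consist of the $a\in T(K_v)$ with $|\alpha(a)|\ge1$ for all simple roots $\alpha$. There is a bounded subgroup $U$ giving the Cartan and Iwasawa decompositions [St, §8]
$$G(K_v)=UT^+U=UB(K_v).$$
Fix a Cartan decomposition of each $x\in G(K)$, with middle factor $a(x)$. Write $x_n=k_na_nl_n$ for that of $x_n$. In the irreducible representation of highest weight $\chi$, we have $\|x\|\asymp|\chi(a(x))|$.

Let $\Theta$ be the set of simple roots $\alpha$ for which $|\alpha(a(x))|$ is unbounded on the semigroup generated by $\operatorname{supp}\mu$. **Let $P=P_v\supset B$ be the parabolic subgroup whose Levi factor has the simple roots outside $\Theta$.** Let $N^-$ be the unipotent radical of the opposite parabolic. For $\xi\in(G/P)(K_v)$, choose measurably $k_\xi\in U$ with $\xi=k_\xi P$.

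Over $\mathbb R$, convergence to the limit flag goes back to Furstenberg and to Guivarc'h–Raugi [GR].

**Lemma 7.** *The sequence $x_nP$ converges in probability to a point $\xi$. For every $\varepsilon>0$ there is a bounded set $\Omega\subset G(K_v)$ such that, for all large $n$,*
$$\mathbb P\big(x_n\in k_\xi\,a_n\,\Omega\big)\ge1-\varepsilon .$$

*Proof.* If $\Theta$ is empty, then $P=G$, the walk stays in a bounded set, and the lemma is clear. Assume $\Theta\neq\emptyset$.

*Step 1: $|\alpha(a_n)|\to\infty$ in probability for each $\alpha\in\Theta$.*

Take a dominant weight $\chi$ with $\langle\chi,\alpha^\vee\rangle=r>0$ that is orthogonal to the other simple coroots. In its irreducible representation put $\sigma(x)=\|x\|^2/\|\wedge^2x\|$. All other weights are at most $\chi-\alpha$, and $\chi-r\alpha$ is a weight. Hence
$$C^{-1}|\alpha(a(x))|\le\sigma(x)\le C|\alpha(a(x))|^r .$$
By Lemma 5(i) and the submultiplicativity of $\|\wedge^2\cdot\|$, there are $m$ and $c'>0$ such that, for any group elements $y,y'$,
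$$\sigma(yx_my')\ge c'\sigma(y)\sigma(y')\quad\text{with probability at least }1-\varepsilon. \tag{12}$$

Let $w$ be a product of $\ell$ elements of $\operatorname{supp}\mu$. Cut time into blocks of length $m+\ell+m$. With probability tending to one, some block before time $n$ has middle product $w$. Take the first such block. Its two outer products are independent copies of $x_m$, independent of the other increments. Applying (12) twice gives $\sigma(x_n)\ge c''\sigma(w)$ with probability at least $1-2\varepsilon-o(1)$, where $c''$ does not depend on $w$. Since $\sigma(w)$ can be arbitrarily large, the claim follows.

Thus $\gamma_n:=\max_{\alpha\in\Theta}|\alpha(a_n)|^{-1}$ tends to zero in probability.

*Step 2: convergence.*

Take a dominant weight $\chi$ that is positive on exactly the simple coroots of $\Theta$. Let $e$ be a highest weight vector, and let $\Delta(g)$ be the $e$-coordinate of $ge$ in a weight basis. The set $\{\Delta\ne0\}$ is the big cell $N^-P\cong N^-\times P$. The coordinates of the $N^-$ component are polynomials in the entries of $g$ and in $1/\Delta(g)$. So this component is bounded when $g$ is bounded and $|\Delta(g)|$ is bounded below.

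Let $k\in U$ be random and independent of $x_n$. Every weight other than $\chi$ is at most $\chi-\alpha$ for some $\alpha\in\Theta$. Therefore
$$\|x_nke\|\le C\|x_n\|\big(|\Delta(l_nk)|+\gamma_n\big).$$
By (11) and Step 1, for large $n$ the number $|\Delta(l_nk)|$ is bounded below with probability at least $1-\varepsilon$, uniformly in the law of $k$. On this event $l_nk\in uP$, with $u$ in a bounded subset of $N^-(K_v)$ depending only on $\varepsilon$, and
$$x_nkP=k_n\,(a_nua_n^{-1})\,P. \tag{13}$$
In a weight basis of a faithful representation, $\|a_nua_n^{-1}-1\|\le C_\varepsilon\gamma_n$.

An equivariant projective embedding gives $(G/P)(K_v)$ a complete separable metric for which $U$ acts by uniformly Lipschitz maps. So $\operatorname{dist}(x_nkP,k_nP)\to0$ in probability, uniformly in the law of $k$. Apply this with $kP=P$, and with $kP=g_{n+1}\cdots g_MP$ for $M>n$. It shows that $x_nP$ is Cauchy in probability.

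The limit $\xi$ satisfies $\xi=x_n\xi'$, where $\xi'$ is the limit for the increments after time $n$. In particular $\xi$ defines a $\mu$-boundary.

*Step 3: locating $x_n$.*

Apply (13) with $k=k_{\xi'}$. On the same event, $k_na_nua_n^{-1}=k_\xi p$ with $p$ in a bounded subset of $P(K_v)$. Thus
$$x_n=k_\xi\,a_n\,(a_n^{-1}pa_n)\,u^{-1}l_n .$$
It remains to bound $a_n^{-1}pa_n$. In a weight basis, conjugation multiplies each non-zero entry of $p$ by a factor $\prod_\alpha\alpha(a_n)^{-m_\alpha}$, where $m_\alpha\ge0$ for $\alpha\in\Theta$. For $\alpha\notin\Theta$ we have $1\le|\alpha(a_n)|\le C$. So these factors are bounded. ∎

### 5.3. A substitute for discreteness

**Lemma 8.** *There is a finite set $S_0$ of places with the following property. For every $C$ there is a finite set $S\supset S_0$ such that, for every $C'$, the set*
$$\{r\in\mathcal R:\ |r|_v\le C\text{ for }v\in S_0,\ \ |r|_v\le C'\text{ for }v\in S\}$$
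*is finite. If $K$ is a number field or has positive characteristic, $S$ does not depend on $C$.*

*Proof.* By Noether normalisation, $\mathcal R$ is contained in a finite ring extension, inside $K$, of
$$\mathcal R_0=\mathbb F_p[t_1,\dots,t_s]\qquad\text{or}\qquad\mathcal R_0=\mathbb Z[1/N][t_1,\dots,t_s].$$
Let $K_0=\operatorname{Frac}\mathcal R_0$. The minimal polynomial of $r\in\mathcal R$ over $K_0$ has bounded degree and coefficients in $\mathcal R_0$. A bound on $r$ at all extensions of a place of $K_0$ bounds these coefficients at that place.

Let $S_0$ consist of the extensions of the total degree valuation, with $S_0=\emptyset$ if $s=0$. The first condition bounds the degrees of the coefficients by some $D=D(C)$. In positive characteristic this suffices.

In characteristic zero, choose finitely many points of $\mathbb C^s$, each with algebraically independent coordinates, such that a polynomial of degree at most $D$ is determined by its values at them. Add to $S_0$ the extensions of the corresponding embeddings $K_0\to\mathbb C$. Add also the extensions of the $p$-adic Gauss absolute values for $p\mid N$. The coefficients are then polynomials of bounded degree, whose own rational coefficients have bounded size and bounded denominators. There are finitely many of these. ∎

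### 5.4. Maximality

Fix finitely many dominant weights that span the character group of $T$ over $\mathbb Q$. Let $Y_v(x)$ list the integer parts of $\log\|x\|_v$ in the corresponding irreducible representations. Write $a_v(x)$ for the Cartan factor at $v$. If $Y_v(x)=Y_v(x')$, then $a_v(x)^{-1}a_v(x')$ lies in a fixed bounded set.

By Lemma 7, choose bounded sets $\Omega_v$ for $v\in S_0$ such that, for large $n$, with probability at least $3/4$ the element $x=x_n$ satisfies
$$x\in k_{\xi_v}\,a_v(x)\,\Omega_v \tag{14}$$
for all $v\in S_0$. Suppose $x$ and $x'$ satisfy (14) for the same $\xi_v$, and have the same $Y_v$. Then
$$x^{-1}x'\in\Omega_v^{-1}a_v(x)^{-1}a_v(x')\,\Omega_v .$$
So the entries of $x^{-1}x'$ are bounded on $S_0$ by a constant $C$, independent of $n$ and of the boundary point.

Take $S$ from Lemma 8 for this $C$. Choose $\Omega_v$ for $v\in S\setminus S_0$ so that $x_n$ satisfies (14) on all of $S$ with probability at least $1/2$ for large $n$. Put $\xi=(\xi_v)_{v\in S}$ and $Y=(Y_v)_{v\in S}$. The entries of $x^{-1}x'$ lie in $\mathcal R$, so Lemma 8 gives a constant $M$ with the following property. For given values of $\xi$ and $Y$, at most $M$ elements of the group satisfy (14) on all of $S$.

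By Lemma 6, $H(Y(x_n))=o(n)$. Markov's inequality then gives a set of $e^{o(n)}$ values that contains $Y(x_n)$ with probability at least $3/4$. Altogether we obtain sets $C_n(\xi)$, depending measurably on $\xi$, with
$$\sup_\xi|C_n(\xi)|\le e^{o(n)},\qquad \mathbb P\big(x_n\in C_n(\xi)\big)\ge\tfrac14\quad\text{for large }n .$$

Let $h=\lim-\frac1n\log\mathbb P(x_n\mid\xi)$. If $h>0$, then
$$\mathbb P(x_n\in C_n(\xi))\le o(1)+e^{o(n)}e^{-hn/2}\longrightarrow0,$$
a contradiction. So $h=0$, and Kaimanovich's criterion shows that $\xi$ gives the Poisson boundary. ∎
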